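# Fefferman's SAK principle in every dimension, and maximal regularity for degenerate diffusions with drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a,b$ be second-order symbols on $\mathbb R^n$ with $|a|\le b$. We prove that $\|a^wu\|\le C_\varepsilon(\|b^wu\|+\|u\|_{H^\varepsilon})$ for every $\varepsilon>0$, as conjectured by Fefferman. There is no restriction on the dimension or the characteristic set, and $b^w$ need not be subelliptic. Up to the same $\varepsilon$, operator domination is equivalent to form domination and to a comparison of symbols on testing boxes, and it extends to all powers. The estimate persists when an arbitrary drift is added to $b^w$. The loss $\varepsilon$ cannot be removed in general.

## 1. Introduction

Write $S^m=S^m_{1,0}(\mathbb R^n\times\mathbb R^n)$, with estimates uniform in $x$. We denote the Weyl quantization by $a^w$ and the $H^\sigma$ norm by $\|\cdot\|_\sigma$. A priori inequalities are stated for $u\in\mathcal S(\mathbb R^n)$.

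### 1.1 The problem and earlier results

For noncommuting positive operators, $A\le B$ does not imply $A^2\le CB^2$. Ter Elst and Robinson [ER], extending a local result of Fefferman and Phong [FP3], proved this implication and its analogue for all powers in one important case: $B$ is a second-order differential operator with smooth coefficients, and $A$ is a fractional power of the Laplacian.

The general question goes back to Fefferman's SAK principle [F, p. 130]. It predicts that, for $a,b\in S^2$,
$$
|a|\le b\quad\Longrightarrow\quad \|a^wu\|\le C_\varepsilon\big(\|b^wu\|+\|u\|_\varepsilon\big)\qquad(\varepsilon>0).\tag{1.1}
$$
It also predicts that it suffices to compare the maxima of the symbols on suitable canonical images of the unit cube. The analogue of (1.1) for quadratic forms is the Fefferman–Phong inequality [FP1]. Fefferman outlined a programme of approximate diagonalization in [F]; see [He, MM1] for the status of the conjecture. The best earlier results known to me are the following.

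- Hérau [He] proved (1.1) for $n=1$.
- Maniccia and Mughetti proved the principle for a class of Grushin-type operators on $\mathbb R^2$ [MM1], and for a class with symplectic characteristic manifold [MM2].
- Mustapha [Mu] gave a version comparing powers of subelliptic operators in the Weyl–Hörmander calculus.
- For subelliptic differential operators, maximal estimates are due to Rothschild and Stein [RS] for sums of squares with drift, and to Fefferman and Sánchez-Calle [FS, S] for self-adjoint operators that need not be sums of squares.
- For general operators with nonnegative characteristic form and drift, Oleĭnik and Radkevič [OR] proved non-sharp subelliptic estimates under a bracket condition.

### 1.2 New results

Fix $0\le b\in S^2$ and $0<\varepsilon\le2$. Choose $C_0\ge0$ with $b^w+C_0\ge0$, and put
$$
b_\varepsilon=b+C_0+\langle\xi\rangle^\varepsilon,\qquad B=b_\varepsilon^w\ge\langle D\rangle^\varepsilon .
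$$

Let $\square=[-1,1]^{2n}$. A *family of testing boxes* is a family of sets $\Phi(\square)$, where each $\Phi=(x,\xi)$ is a canonical diffeomorphism of $\mathbb R^{2n}$ satisfying
$$
|\partial^\alpha x|+\lambda^{-1}|\partial^\alpha\xi|\le C_\alpha\lambda^{-\delta|\alpha|},\qquad |\alpha|\ge1,\quad\lambda=\langle\xi(0)\rangle .
$$
The constants $\delta>0$ and $C_\alpha$ are common to the family.

**Theorem 1 (SAK principle).** *There is a family $\mathcal F$ of testing boxes, depending only on $b_\varepsilon$ and $\varepsilon$, such that the following are equivalent for every complex $a\in S^2$:*

1. $|(a^wu,u)|\le C(Bu,u)$ *for some $C$;*
2. $\|a^wu\|\le C\|Bu\|$ *for some $C$;*
3. $\max_{\mathcal B}|a|\le C\max_{\mathcal B}b_\varepsilon$ *for some $C$ and all $\mathcal B\in\mathcal F$.*

*In particular, (1.1) holds in every dimension. If $a_1,\dots,a_m$ satisfy these conditions, then*
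$$
\|a_1^w\cdots a_m^wu\|\le C\|B^mu\|.\tag{1.2}
$$

**Theorem 2 (arbitrary drift).** *For every real $f\in S^1$,*
$$
\|Bu\|+\|f^wu\|\le C\|(B+if^w)u\|.
$$

**Corollary 3 (all powers).** *Suppose $a\in S^2$ and $0\le a^w\le CB$. Then the Friedrichs extensions satisfy $D(B^\sigma)\subset D((a^w)^\sigma)$ for every $\sigma\ge0$.*

*If $B_0=b^w+C_0+1\ge c\langle D\rangle^{2\gamma}$ for some $c>0$ and $\gamma\in(0,1]$, then this statement and (1.2) hold with $B_0$ in place of $B$, for operators that are form-bounded by $B_0$.*

For real coefficients, [ER, Corollary 1.2] is the case $a=\langle\xi\rangle^{2\gamma}$.

**Corollary 4 (maximal regularity).** *Let $H=-\sum\partial_ic_{ij}\partial_j$, where $(c_{ij})\ge0$ is real symmetric with entries in $C_b^\infty(\mathbb R^n)$. Let $X_0,X_1,X_2$ be real $C_b^\infty$ vector fields with $(X_l\cdot\xi)^2\le\sum c_{ij}\xi_i\xi_j$ for $l=1,2$. Then, for every $\varepsilon>0$,*
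$$
\|Hu\|+\|X_0u\|+\|X_1X_2u\|\le C_\varepsilon\big(\|(H+X_0)u\|+\|u\|_\varepsilon\big).
$$
*If $\|u\|_\gamma\le C(\|(H+X_0)u\|+\|u\|)$ for some $\gamma>0$, then $\|u\|_\varepsilon$ may be replaced by $\|u\|$.*

Thus the $L^2$ maximal estimate of Rothschild and Stein holds for every subelliptic operator of this form, whether or not $H$ is a sum of squares. Up to $\varepsilon$, it needs no bracket condition at all. Section 7 shows that (1.1) fails for $\varepsilon=0$.

### 1.3 Method

We first prove a time-averaged bound $O(T^{-m})$ for $a_1^w\cdots a_m^we^{-T(B+if^w)}$. This concerns a single time scale, so it tolerates any finite loss of derivatives measured at that scale. We cut and bend phase space until the evolution equation satisfies a uniform bracket condition on every piece. Non-sharp hypoellipticity then gives the bound, and almost orthogonality between time scales gives the sharp inequality. No diagonalization is needed.

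The cutting and bending adapts that of Fefferman and Phong [FP1, FP2, F], who also used rescaled non-sharp estimates in [FP3]. Section 4 follows the commutator method of Kohn [K] and Oleĭnik–Radkevič [OR]. The quadratic estimate in Section 5 is in the manner of McIntosh [Mc].

## 2. The problem at a fixed frequency

All objects below occur in families. Symbol seminorms and the constants in $\lesssim$, $\approx$, $O(\cdot)$ are uniform over the family. They may depend on $n,\varepsilon,m$ and on the seminorms and constants in the hypotheses.

We use the Weyl–Hörmander calculus $S(M,g)$ [Hö, §§18.4–18.6]. Its constants depend only on seminorms and on the structure constants of $g$ and $M$; see also [D]. If $g$ has Planck function $h\le1$ and $0\le p\in S(h^{-2},g)$, the Fefferman–Phong inequality states that $p^w\ge-C$.

Call a real $r\in S(h^{-1},g)$ *subunit* if $r^2\lesssim p$. Applying the inequality to $Cp-r^2$ gives
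$$
\|r^wu\|^2\lesssim((p^w+C)u,u).\tag{2.1}
$$
Glaeser's inequality $|dp|_g^2\lesssim h^{-2}p$ shows that $\{p,q\}/M$ is subunit for every real $q\in S(M,g)$.

### 2.1 Setting

Throughout Sections 2–5, $\lambda$ is large and
$$
\nu=\lambda^{\varepsilon/10},\qquad\mu=\lambda^\varepsilon,\qquad\Gamma=\lambda^{-1}|dY|^2\quad(Y\in\mathbb R^{2n}).
$$
In these sections $a,b,f$ denote symbols with
$$
a,b\in S(\lambda^2,\Gamma),\qquad b\ge\mu,\qquad f\in S(\lambda,\Gamma)\ \text{real}.
$$
Their quantizations $A,B,F$ are bounded, and $B\ge\mu/2$. Put $\mathcal P=B+iF$.

Fix an energy $E\in[\mu,\lambda^2]$ and let $N=E^{1/2}/\nu$. Then
$$
\nu^4\le N\le\lambda/\nu,\qquad E^{-1}\le N^{-2}\le\mu/E.
$$
For $s\in I=[0,3]$ set $A(s)=E^{-1}e^{isF/E}Ae^{-isF/E}$, and define $B(s)$ likewise. The function $V(s)=e^{isF/E}e^{-s\mathcal P/E}u$ satisfies
$$
\partial_sV+B(s)V=0,\qquad\|V(s)\|\le\|u\|.\tag{2.2}
$$

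For $0\le k\le n$ split $Y=(t,\tau,X)$, with $(t,\tau)\in T^*\mathbb R^k$ and $X\in T^*\mathbb R^{n-k}$. Write $z=(s,t)$. In quantization, $s$ is a parameter. For $\nu\le L\lesssim\lambda$ define
$$
\begin{aligned}
g_L^\flat&=N^{-2}|dz|^2+L^{-2}|d\tau|^2+(LN)^{-1}|dX|^2,\\
g_L&=|dz|^2+L^{-2}|d\tau|^2+(LN)^{-1}|dX|^2,\\
g_*&=|dz|^2+\nu^{-2}|d\tau|^2+\nu^{-1}|dX|^2 .
\end{aligned}
$$
We have $g_L^\flat\le g_L\le g_*$, and $g_*$ has Planck constant $\nu^{-1}$.

An operator is *negligible* if its norm is $O(\lambda^{-K})$ for every $K$. We write $\equiv$ for equality modulo such operators. Since $\nu$ is a positive power of $\lambda$, composition in $S(\lambda^C,g_*)$ is given by its asymptotic expansion modulo negligible operators. In particular, symbols with disjoint supports have negligible product.

### 2.2 Three tools

Put $\mathcal G_L=S(\lambda^2,g_L^\flat)$ and fix an integer $d\ge40/\varepsilon$. Since $\lambda^2\nu^{-d}\le N^{-2}$, every $q\in\mathcal G_L$ satisfies
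$$
\partial_z^\alpha q\in S(N^{-2},g_L),\qquad|\partial_Y^\alpha q|\lesssim N^{-2}\qquad(|\alpha|\ge d).\tag{2.3}
$$
We combine this with the following consequence of Taylor's formula and the equivalence of norms on polynomials.

**(P)** *Let $\Omega$ be convex, of diameter $\lesssim1$, and contain a ball of radius $\gtrsim1$. If the derivatives of $q$ of order $d$ are $O(\theta)$ on $\Omega$, then for every $y\in\Omega$,*
$$
\theta+\sup_\Omega|q|\approx\theta+\sum_{|\alpha|<d}|\partial^\alpha q(y)|.
$$

**Lemma 2.1 (Egorov).** *Let $\ell^2=LN$. Let $h_\theta(X)$, $0\le\theta\le1$, be a smooth family of real symbols in $S(\ell^2,\ell^{-2}|dX|^2)$. Let $\kappa_\theta$ be its Hamilton flow, and let $i\partial_\theta W_\theta=h_\theta^wW_\theta$, $W_0=1$. Suppose $q\in S(M,g)$, where $g$ is $g_L$ or $g_L^\flat$ and $M\lesssim\lambda^2$ is constant. Then $W_\theta^*q^wW_\theta\equiv q_\theta^w$, where*
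$$
q_\theta\sim q\circ\kappa_\theta+\sum_{j\ge1}\ell^{-4j}(D_{j,\theta}q)\circ\kappa_\theta\quad\text{in }S(M,g).
$$
*The $D_{j,\theta}$ are differential operators in $\ell\partial_X$ with coefficients in $S(1,\ell^{-2}|dX|^2)$, smooth in $\theta$.*

*Proof.* In the variables $X/\ell$, the flow has bounded derivatives of all positive orders. Composition with it therefore preserves the classes. For $q^\vartheta=q\circ\kappa_\theta\circ\kappa_\vartheta^{-1}$,
$$
\frac d{d\vartheta}W_\vartheta^*(q^\vartheta)^wW_\vartheta=W_\vartheta^*\big(i[h_\vartheta^w,(q^\vartheta)^w]-\{h_\vartheta,q^\vartheta\}^w\big)W_\vartheta .
$$
The Weyl expansion of the middle factor involves only $X$-derivatives and starts at order three. Its symbol thus lies in $S(\ell^{-4}M,g)$. Integrate over $[0,\theta]$, iterate, and sum asymptotically. ∎

**Lemma 2.2.** *Let $(\phi_i)$ and $(\psi_j)$ be bounded families in $S(1,g_*)$, each with $O(\lambda^C)$ members and boundedly overlapping supports. If $\sum|\psi_j|^2\gtrsim1$ on $\bigcup\operatorname{supp}\phi_i$, then*
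$$
\sum\|\phi_i^wv\|^2\lesssim\sum\|\psi_j^wv\|^2+O(\lambda^{-\infty})\|v\|^2 .
$$

*Proof.* Modulo negligible operators, $R=\sum(\phi_i^w)^*\phi_i^w$ and $S=\sum(\psi_j^w)^*\psi_j^w$ have symbols in $S(1,g_*)$. The second symbol is elliptic on the support of the first. A parametrix gives $R\equiv SR'S$ with $R'$ bounded. Finally, $\|Sv\|^2\lesssim(Sv,v)$. ∎

## 3. Decomposition of phase space

### 3.1 Nodes

A *chart* consists of $k$, $L$, a canonical diffeomorphism $\Phi$ of $\mathbb R^{2n}$, and a unitary operator $U$. We require that all derivatives of $\lambda^{-1/2}\Phi$ of positive order are bounded with respect to $g_L^\flat$. In particular,
$$
|\partial^\alpha\Phi|\lesssim\lambda^{1/2}\nu^{-|\alpha|}\qquad(|\alpha|\ge1).\tag{3.1}
$$
We also require that, for every $a\in S(\lambda^2,\Gamma)$,
$$
U^*A(s)U\equiv(\tilde a+a^\circ)^w,\qquad\tilde a=E^{-1}a\circ\exp(sH_f/E)\circ\Phi,\qquad\tilde a,a^\circ\in\mathcal G_L .
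$$
Write $p=\tilde b$. Note that $p\ge\mu/E\ge N^{-2}$.

A *node* is a chart together with a ball $Q\subset\mathbb R^{2n}$ of radius $\approx1$ for $g_L$. If $L=\nu$ we also allow a ball for $g_*$. The following must hold on $I\times5Q$.

**(N1)** $p\in S(L^2,g_L)$, $b^\circ\in S(N^{-2},g_L)$, and $|\tau|\lesssim L$.

**(N2)** For $1\le j\le k$ there are real coefficients in $S(1,g_L)$ such that
$$
\tau_j=\sum_{|\alpha|<d}c_{j\alpha}\,\partial^\alpha_{(s,t_1,\dots,t_{j-1})}\partial_{\tau_j}p+\sum_{i<j}c'_{ji}\tau_i+c''_j .
$$

A node is *terminal* if it also satisfies the next condition.

**(N3)** There is a constant $\rho$ with $1\le\rho\lesssim L$ such that, for
$$
\Lambda=(\rho^2+|\tau|^2)^{1/2},\qquad G=|dz|^2+\Lambda^{-2}|d\tau|^2+\Lambda^{-1}|dX|^2,
$$
we have on $I\times5Q$
$$
p\in S(\Lambda^2,G),\qquad\Lambda^2\lesssim1+|\tau|^2+\sum_{|\alpha|<d}|\partial_z^\alpha p| .
$$

The *root* has $k=0$, $L=\lambda/N$, $\Phi=\mathrm{id}$, $U=1$, and $Q=\{|Y|<2\lambda^{1/2}\}$. It is a node by Lemma 2.1 with $h_\theta=f$ and $\theta=s/E$.

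**Proposition 3.1.** *There is a tree of $O(\lambda^C)$ nodes, with this root and of depth at most $2n+2$, all of whose leaves are terminal. The children of a node $(\Phi,U,Q)$ have a common map $\Phi\circ\kappa$ and a common unitary $UW$. Their balls $Q'$ cover $\kappa^{-1}(2Q)$. The balls $5Q'$ lie in $\kappa^{-1}(4Q)$ and have bounded overlap.*

*Proof.* We describe two generations below a node whose ball is a $g_L$-ball.

**Step 1: a Whitney decomposition.** For $\nu\le L'\lesssim L$ consider the normalized derivatives
$$
D^{L'}_{\alpha\beta\gamma}p=(L')^{|\beta|-2}(L'N)^{|\gamma|/2}\,\partial_z^\alpha\partial_\tau^\beta\partial_X^\gamma p .
$$
Call an index *low* if $|\alpha|<d$ and $2|\beta|+|\gamma|\le3$. For all other indices,
$$
|D^{L'}_{\alpha\beta\gamma}p|\lesssim1\quad\text{on }I\times5Q.\tag{3.2}
$$
This follows from (2.3) if $|\alpha|\ge d$. If $2|\beta|+|\gamma|\ge4$, it follows from (N1), because the exponent of $L'$ is nonnegative.

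For $Y\in\overline{2Q}$, let $L(Y)$ be the least $L'\ge\nu$ such that $|\tau|\le L'$ and $|D^{L'}_{\alpha\beta\gamma}p(0,Y)|\le1$ for all low indices. By (N1), $L(Y)\lesssim L$. Fix $c>0$ so small that the $g_{L(Y)}$-ball $\mathcal D_Y$ of radius $c$ about $Y$ lies in $4Q$. Taylor's formula and (3.2) give
$$
p\in S(L(Y)^2,g_{L(Y)})\quad\text{on }I\times\mathcal D_Y,\tag{3.3}
$$
with seminorms independent of small $c$.

The normalized quantities defining $L(Y)$ therefore vary by $O(c)$ on $\mathcal D_Y$. If $L(Y)>\nu$, one of them equals $1$ at $Y$. After decreasing $c$, we obtain $L(Y')\approx L(Y)$ for $Y'\in\mathcal D_Y\cap\overline{2Q}$.

For any sufficiently small constant $c_4$, the Whitney covering argument now gives $g_{L(Y_i)}$-balls $Q_i$ of radius $c_4$, with centres $Y_i\in\overline{2Q}$, that cover $2Q$. Their dilates $5Q_i$ have bounded overlap. With scale $L(Y_i)$ and unchanged $\Phi,U$, these are nodes. They are the children of the given node.

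Fix one of them. From now on write $L$ for its scale, $Y^0=(t^0,\tau^0,X^0)$ for its centre, and
$$
\ell=(LN)^{1/2},\qquad Z=I\times\{|t-t^0|\le c/2\}.
$$
We choose small constants in the order $c_2,\theta,c_1,c_3,c_4$, and then take $\lambda$ large. Consider the condition
$$
L^{-1}|\tau^0|+L^{-2}\sum_{|\alpha|<d}|\partial_z^\alpha p(0,Y^0)|\ge c_1.\tag{3.4}
$$

**Step 2a: (3.4) holds.** By (P) in $z$, a comparable lower bound holds at $(s,Y^0)$ for every $s\in I$. By (3.3) it persists on $I\times5Q_i$ if $c_4$ is small. The node is terminal, with $\rho=L$.

**Step 2b: (3.4) fails and $L=\nu$.** Cover $2Q_i$ by small $g_*$-balls $Q'$ whose dilates $5Q'\subset4Q_i$ have bounded overlap. We show that each is terminal.

Let $X^1$ be the $X$-coordinate of the centre of $Q'$, and put $p_1(z,\tau)=p(z,\tau,X^1)$. Since $N\ge\nu^4$, (3.3) gives
$$
|\partial_z^\alpha\partial_\tau^\beta\partial_X^\gamma p|\lesssim\nu^{-|\beta|-|\gamma|/2}\qquad(\gamma\ne0).
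$$
Hence $p-p_1\in S(1,g_*)$ on $I\times5Q'$. It suffices to verify (N3) for $p_1$ on $Z\times\{|\tau|\le c\nu/4\}$, where (3.3) applies.

Set $\rho^2=1+\max_Zp_1(\cdot,0)\lesssim\nu^2$. Since $p_1\ge0$ and $|\partial_\tau^2p_1|\lesssim1$, we have $|\partial_\tau p_1(z,0)|\lesssim\rho$. Consequently
$$
p_1\lesssim\Lambda^2,\qquad|\partial_\tau p_1|\lesssim\Lambda,\qquad\rho^2\lesssim1+|\tau|^2+\max_Zp_1(\cdot,\tau).
$$
By (P) and (2.3), the first two bounds extend to all $z$-derivatives, and the third gives the lower bound in (N3). Derivatives with $|\beta|\ge2$ are $O(\nu^{2-|\beta|})=O(\Lambda^{2-|\beta|})$. This proves (N3).

**Step 2c: (3.4) fails and $L>\nu$.** Some low normalized derivative has modulus $1$ at $(0,Y^0)$. By (P) there is $z^*\in Z$ such that
$$
R(\hat\tau,\hat X)=L^{-2}p(z^*,\tau^0+L\hat\tau,X^0+\ell\hat X)
$$
satisfies $|\partial_{\hat\tau}^\beta\partial_{\hat X}^\gamma R(0)|\ge c_2$ for some $2|\beta|+|\gamma|\le3$. The function $R$ is nonnegative and has bounded derivatives on the ball of radius $c/2$. Also $R(0)\lesssim c_1$, so we may arrange $R(0)\le\theta^4$.

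We claim that $|R_{XX}(0)|\ge\theta^2$ if $\theta$ is small. Otherwise, on the unit ball, $R(\theta^2\hat\tau,\theta\hat X)$ differs by $O(\theta^4)$ from
$$
\theta R_X[\hat X]+\theta^2R_\tau[\hat\tau]+\theta^3R_{\tau X}[\hat\tau,\hat X]+\tfrac16\theta^3R_{XXX}[\hat X^3],
$$
where the derivatives are taken at $0$. This polynomial has mean zero and is bounded below by $-C\theta^4$. Its $L^1$ norm, and hence each of its coefficients, is $O(\theta^4)$. Thus all derivatives with $2|\beta|+|\gamma|\le3$ are $O(\theta)$, a contradiction. The claim follows, and in particular $k<n$.

Translate $X^0$ to the origin and put $w(X)=p(z^*,0,X)$. Since $|\tau^0|<c_1L$, the nonnegative function $L^{-2}w(\ell\,\cdot)$ has, at $0$, value $O(c_1)$, gradient $O(c_1^{1/2})$, and Hessian of norm at least $\theta^2/2$.

Write $X=(y,\eta,X')$, where $(y,\eta)$ is a conjugate pair. Linear symplectic isometries act transitively on the sphere, so we may assume $|\partial_\eta^2w(0)|\gtrsim\theta^2L^2\ell^{-2}$. For small $c_1$, the implicit function theorem gives
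$$
\partial_\eta w=L^2\ell^{-2}e(X)\big(\eta-\psi(y,X')\big)\qquad(|X|\le c_3\ell).
$$
Here $e^{\pm1}\in S(1,\ell^{-2}|dX|^2)$, and $\psi$ extends to a global real symbol in $S(\ell,\ell^{-2}|dX|^2)$.

Let $\kappa_\vartheta$ be the flow of $h_\vartheta=-y\psi(\vartheta y,X')$, multiplied by a cutoff in $y/\ell$ equal to $1$ near $[-1,1]$. The flow preserves $y$. For $|y|\le\ell$, direct differentiation gives
$$
(\partial_\vartheta+\{h_\vartheta,\cdot\})\big(\eta-\vartheta\psi(\vartheta y,X')\big)=0 .
$$
Hence $(\eta-\psi)\circ\kappa_1=\eta$ there. Since $\partial_\eta=\{\cdot,y\}$, this derivative commutes with composition by $\kappa_1$.

After composing with $\kappa_1$, set $t_{k+1}=\ell y/L$ and $\tau_{k+1}=L\eta/\ell$. Then
$$
\ell^{-2}(dy^2+d\eta^2)=N^{-2}dt_{k+1}^2+L^{-2}d\tau_{k+1}^2 .
$$
So this dilation preserves $g_L^\flat$, and the new $g_L$ dominates the old one.

Let $\kappa$ be the whole change of variables. Quantize its affine factors exactly and $\kappa_1$ by Lemma 2.1, obtaining a unitary $W$. This gives a chart with $k+1$ in place of $k$. Condition (N1) holds on $I\times\kappa^{-1}(5Q_i)$, because the expansion in Lemma 2.1 is local and $L^2\ell^{-4}=N^{-2}$. The identities (N2) for $j\le k$ persist, because $\kappa$ acts only on the old variable $X$.

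In the new coordinates,
$$
(\partial_{\tau_{k+1}}p)\big|_{(s,t_1,\dots,t_k)=z^*,\ \tau_1=\dots=\tau_k=0}=(e\circ\kappa)\,\tau_{k+1}.
$$
Restoring the actual values of $\tau_1,\dots,\tau_k$ changes the left side by an $S(1,g_L)$-linear combination of these variables, by (3.3). Next expand to order $d$ about the actual value of $(s,t_1,\dots,t_k)$. The remainder lies in $S(1,g_L)$ by (2.3). Dividing by $e\circ\kappa$ gives (N2) for $j=k+1$.

Finally, cover $\kappa^{-1}(2Q_i)$ by small balls for the new $g_L$, with boundedly overlapping fivefold dilates inside $\kappa^{-1}(4Q_i)$. These are the children of $Q_i$. Apply Step 1 to each of them.

Step 2c occurs at most $n$ times along any branch. The depth is therefore at most $2n+2$, and all constants remain uniform. Each covering has polynomially many members. ∎

At each node choose cutoffs $0\le\chi_i\le1$, $i=1,\dots,4$, bounded in the symbol class of the metric defining $Q$. We take $\chi_i=1$ on $iQ$ and $\operatorname{supp}\chi_i\subset(i+\frac12)Q$. Lemmas 2.1 and 2.2, applied at each generation, give
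$$
\begin{gathered}
\|\chi_{1,\mathrm{root}}^wv\|^2\lesssim\sum_{\text{leaves}}\|\chi_1^wU^*v\|^2+O(\lambda^{-\infty})\|v\|^2,\\
\sum_{\text{leaves}}\|\chi_4^wU^*v\|^2\lesssim\|v\|^2 .
\end{gathered}\tag{3.5}
$$

### 3.2 Dominated symbols

When $f=0$, the *boxes of $b$* are the sets $\Phi(Y+\square)$. Here $E$ ranges over $[\mu,\lambda^2]$, the node ranges over the corresponding tree, and $Y\in5Q$.

Call $a\in S(\lambda^2,\Gamma)$ *dominated* if either $|a|\lesssim b$ everywhere, or $f=0$ and $\max_{\mathcal B}|a|\lesssim\max_{\mathcal B}b$ for all boxes $\mathcal B$ of $b$. Write $Jq=\sum_{|\alpha|<d}|\partial_Y^\alpha q|$.

**Lemma 3.2.** *If $a$ is dominated, then at every node, on $I\times5Q$,*
$$
\tilde a\in S(L^2,g_L),\qquad a^\circ\in S(N^{-2},g_L),\tag{3.6}
$$
$$
J\tilde a\lesssim Jp.\tag{3.7}
$$
*If $f=0$ and $|(Au,u)|\lesssim\|Bu\|\,\|u\|$ for all $u$, then $a$ is dominated.*

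*Proof.* By (P), (2.3) and $p\ge N^{-2}$, inequality (3.7) at $(s,Y)$ is equivalent to
$$
\max_{Y+\square}|\tilde a(s,\cdot)|\lesssim\max_{Y+\square}p(s,\cdot).
$$
So it holds for dominated $a$. Also, (3.6) holds at the root for every $a$.

We show that (3.6) and (3.7) at a node imply (3.6) at its children. For a child of scale $L'$ from Step 1, we have $|\tilde a|\lesssim Jp\lesssim(L')^2$. The proof of (3.2) bounds all normalized derivatives of $\tilde a$ of total order at least $d+3$. The others are then bounded by (P), with $d+3$ in place of $d$. In Step 2b nothing changes. In Step 2c we use Lemma 2.1, exactly as for $b$. This proves the first assertion.

For the second assertion it now suffices to show that (3.6) implies (3.7) at each node. Weyl quantization is injective. Hence there are finitely many $\varphi_i\in\mathcal S$ such that $\sum_i|(q^w\varphi_i,\varphi_i)|$ is a norm on polynomials of degree less than $d$. Let $\varphi_{i,Y}$ be their phase-space translates to $Y$. For $q\in\mathcal G_L$, Taylor's formula and (2.3) give
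$$
Jq(Y)\lesssim\sum_i|(q^w\varphi_{i,Y},\varphi_{i,Y})|+N^{-2},\qquad\|q^w\varphi_{i,Y}\|\lesssim Jq(Y)+N^{-2}.
$$
Apply the hypothesis to $u=U\varphi_{i,Y}$. We get $J(\tilde a+a^\circ)\lesssim J(p+b^\circ)+N^{-2}$. On $5Q$ we have $Ja^\circ+Jb^\circ\lesssim N^{-2}\le p$, and (3.7) follows. ∎

## 4. Uniform hypoellipticity at a leaf

In this section, unlabelled norms and inner products are those of $L^2(I\times\mathbb R^n)$.

**Proposition 4.1.** *Let $a_1,\dots,a_m$ be dominated, and let $V$ solve (2.2) with $\|u\|_{L^2(\mathbb R^n)}=1$. For every fixed $K$, at every leaf,*
$$
\|\chi_1^wU^*A_1(s)\cdots A_m(s)V\|_{L^2([1,2]\times\mathbb R^n)}\lesssim\mathcal N:=\|\chi_4^wU^*V\|+\lambda^{-K}.
$$

*Proof.* As a metric in $Y$, $G$ is uniformly slowly varying and temperate, and $G^\sigma=\Lambda^2G$. Write $\Sigma^j=S(\Lambda^j,G)$. An operator has *order $j$* if its symbol lies in $\Sigma^j$. We also write $\Lambda$ for the corresponding Fourier multiplier.

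On $5Q$ we have $\Lambda\lesssim L$. Hence the cutoffs $\chi_i$, and $\chi_4$ times the coefficients in (N2), belong to $\Sigma^0$. Put
$$
\mathcal L=\partial_s+(\chi_4p)^w+(\chi_4b^\circ)^w,\qquad P=(\chi_4p)^w+C\ge1 .
$$
Here $0\le\chi_4p\in\Sigma^2$ and $\chi_4b^\circ\in\Sigma^0$. "Subunit" refers to $\chi_4p$.

For $w\in C_c^1((0,3);\mathcal S)$ let $\|w\|_P^2=(Pw,w)$ and $\|w\|_{\mathcal L}=\|\mathcal Lw\|+\|w\|$. Then
$$
\|w\|_P^2\le\operatorname{Re}(\mathcal Lw,w)+C\|w\|^2\lesssim\|w\|_{\mathcal L}^2.\tag{4.1}
$$
For $q\in\Sigma^j$,
$$
\|\Lambda^{-j}[\mathcal L,q^w]w\|+\|[\mathcal L,q^w]\Lambda^{-j}w\|\lesssim\|w\|_P.\tag{4.2}
$$
Indeed, both operators have symbol $-i\Lambda^{-j}\{\chi_4p,q\}$ modulo $\Sigma^0$, and (2.1) applies to its real and imaginary parts.

**Step 1: commutators.** Say that a real $r\in\Sigma^1$ has *gain* $\delta\in(0,1]$ if
$$
\|\Lambda^{\delta-1}r^ww\|\lesssim\|w\|_{\mathcal L}.
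$$
Subunit symbols and the constant $1$ have gain $1$. Multiplication by a real element of $\Sigma^0$ preserves gain. Suppose that $r$ has gain $\delta$.

*(a) If $h$ is subunit, then $r_1=\{h,r\}$ has gain $\delta/2$.* The operator $T=\Lambda^{\delta-2}r_1^w$ has order $\delta-1$, and
$$
\|\Lambda^{\delta/2-1}r_1^ww\|^2=i(r^ww,h^wTw)-i(h^ww,r^wTw)+O(\|w\|^2).
$$
The commutators $[h^w,T]$ and $[r^w,T]$ also have order $\delta-1$. Moving $T$ to the left bounds the right side by a constant times
$$
\big(\|\Lambda^{\delta-1}r^ww\|+\|w\|\big)\big(\|h^ww\|+\|w\|\big)\lesssim\|w\|_{\mathcal L}^2 .
$$

*(b) The symbol $r_1=\partial_sr$ has gain $\delta/4$.* Put $T=r_1^w\Lambda^{\delta/2-2}$ and $R=Tr^w$, of orders $\delta/2-1$ and $\delta/2$. With dots denoting $s$-derivatives,
$$
\begin{aligned}
\|\Lambda^{\delta/4-1}r_1^ww\|^2&=(\dot Rw,w)-(\dot Tr^ww,w)\\
&=-(\dot w,R^*w)-(Rw,\dot w)+O(\|w\|_{\mathcal L}^2).
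\end{aligned}
$$
Let $R'$ be $R$ or $R^*$. The gain of $r$ gives $\|\Lambda^{\delta/2}R'w\|\lesssim\|w\|_{\mathcal L}$. By (4.2), $\|\Lambda^{-\delta/2}\mathcal LR'w\|\lesssim\|w\|_{\mathcal L}$. The first inequality in (4.1) now yields $\|R'w\|_P\lesssim\|w\|_{\mathcal L}$. Since $\partial_s=\mathcal L-P$ modulo a bounded operator, Cauchy–Schwarz for $P$ gives $|(\dot w,R'w)|\lesssim\|w\|_{\mathcal L}^2$. This proves (b).

**Step 2: the bracket condition.** A *word* is a symbol obtained from a subunit symbol by finitely many applications of $\partial_s$ and of $\{h,\cdot\}$ with $h$ subunit. Let $\mathcal J$ be the module over the real symbols in $\Sigma^0$ generated by $1$ and the words. By Step 1, its elements have positive gain.

The Jacobi identity and $\{\partial_sr,\cdot\}=[\partial_s,\{r,\cdot\}]$ show that the bracket of two words is a linear combination of words. By Leibniz's rule, $\mathcal J$ is closed under $\partial_s$ and Poisson brackets.

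Let $\mathcal J'$ be the set of restrictions of elements of $\mathcal J$ to $I\times4Q$. It contains $\partial_{\tau_j}p$ and $p/\Lambda$, which are restrictions of subunit symbols. Since $\partial_{t_i}=\{\tau_i,\cdot\}$, induction on $j$ in (N2) gives $\tau_1,\dots,\tau_k\in\mathcal J'$. Hence $\Lambda^{-1}\partial_z^\alpha p\in\mathcal J'$.

Let $r_l$ run through $1$, the $\tau_j$, and the $\Lambda^{-1}\partial_z^\alpha p$ with $|\alpha|<d$. By (N3), $\omega=\sum r_l^2\approx\Lambda^2$ on $I\times5Q$. Therefore $\Lambda=\sum(\Lambda r_l/\omega)r_l\in\mathcal J'$.

The number of operations used depends only on $n$ and $d$. We have thus found $\delta=\delta(n,d)>0$ and $r\in\Sigma^1$ with
$$
r=\Lambda\ \text{ on }I\times4Q,\qquad\|\Lambda^{\delta-1}r^ww\|\lesssim\|w\|_{\mathcal L}.\tag{4.3}
$$

**Step 3: iteration.** Let $\Sigma_c^j$ consist of the symbols in $\Sigma^j$ supported in $[\theta,3-\theta]\times(3-\theta)Q$ for some fixed $\theta>0$. Constants may depend on $\theta$. Put $V'=U^*V$ and $v=\chi_3^wV'$. Then $\|v\|\lesssim\mathcal N$.

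By (2.2) and the $g_*$-calculus,
$$
\mathcal Lv=[\mathcal L,\chi_3^w]\chi_4^wV'+O(\lambda^{-\infty}).
$$
For $q\in\Sigma_c^j$, the norm of $q^w$ is polynomially bounded in $\lambda$. The operator $q^w[\mathcal L,\chi_3^w]$ has order $-\infty$, since $\chi_3=1$ near $\operatorname{supp}q$. Hence
$$
\|q^w\mathcal Lv\|\lesssim\mathcal N\qquad(q\in\Sigma_c^j,\ j\text{ arbitrary}).\tag{4.4}
$$

Let $(H_\sigma)$ be the assertion that $\|q^wv\|\lesssim\mathcal N$ for all $q\in\Sigma_c^\sigma$. It holds for $\sigma=0$. Assume $(H_\sigma)$, and take a real $q\in\Sigma_c^\sigma$. Choose a real $\zeta\in\Sigma_c^0$ equal to $1$ near $\operatorname{supp}q$.

The leading symbol of $q^w[\mathcal L,q^w]$ is purely imaginary. Its self-adjoint part $R$ therefore has order $2\sigma$, with symbol supported in $\operatorname{supp}q$ modulo $\Sigma^{-\infty}$. By $(H_\sigma)$,
$$
|(Rv,v)|\le\|\Lambda^{-\sigma}Rv\|\,\|\Lambda^\sigma\zeta^wv\|+C\|v\|^2\lesssim\mathcal N^2 .
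$$
Together with (4.1) and (4.4), this gives $\|q^wv\|_P\lesssim\mathcal N$. The same bound holds with $\zeta\Lambda^\sigma$ in place of $q$.

Modulo order $-\infty$ we have $[\mathcal L,q^w]=[\mathcal L,q^w]\Lambda^{-\sigma}(\zeta\Lambda^\sigma)^w$. So (4.2) and (4.4) imply $\|q^wv\|_{\mathcal L}\lesssim\mathcal N$. Now apply (4.3) to $w=q^wv$. The symbol of $\Lambda^{\delta-1}r^wq^w$ equals $\Lambda^\delta q$ modulo $\Sigma_c^\sigma+\Sigma^{-\infty}$. This proves $(H_{\sigma+\delta})$. Hence $(H_\sigma)$ holds for every $\sigma$.

**Step 4: conclusion.** By Lemma 3.2, (N3) and (2.3), the symbols $q_i=\chi_4(\tilde a_i+a_i^\circ)$ belong to $S(\Lambda^2,|dY|^2)$, uniformly in $s$. The calculus for the Euclidean metric shows that $q_1^w\cdots q_m^w\Lambda^{-2m}$ is uniformly bounded. The $g_*$-calculus gives
$$
\chi_1^wU^*A_1(s)\cdots A_m(s)V=\chi_1^wq_1^w\cdots q_m^w\chi_2^wv+O(\lambda^{-\infty}).
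$$
Finally, $(H_{2m})$ bounds $\Lambda^{2m}\chi_2^wv$ in $L^2([1,2]\times\mathbb R^n)$ by $C\mathcal N$. ∎

## 5. Summing the time scales

**Theorem 5.1.** *Let $a_1,\dots,a_m$ be dominated, with at least one of them supported in $\{|Y|\le\lambda^{1/2}\}$. Then $\mathbf A=A_1\cdots A_m$ satisfies $\|\mathbf Au\|\lesssim\|\mathcal P^mu\|$.*

*Proof.* We first show that
$$
\int_1^2\|T^m\mathbf Ae^{-sT\mathcal P}u\|^2\,ds\lesssim\|u\|^2\qquad\text{for all }T>0.\tag{5.1}
$$

Let $T=1/E\in[\lambda^{-2},\mu^{-1}]$. The integrand equals $\|\mathbf A(s)V(s)\|^2$, where $\mathbf A(s)=A_1(s)\cdots A_m(s)$. The flow $\exp(sH_f/E)$ moves points by $O(\lambda^{1/2}/E)$. The support assumption and Lemma 2.1 therefore give $\mathbf A(s)\equiv\chi_{1,\mathrm{root}}^w\mathbf A(s)$. Now (5.1) follows from (3.5) and Proposition 4.1, with $K$ large enough to absorb the number of leaves.

For $T<\lambda^{-2}$, use $\|A_i\|\lesssim\lambda^2$. For $T>\mu^{-1}$, use $\|e^{-\sigma\mathcal P}\|^2\le e^{-\mu\sigma}$ and the case $T=\mu^{-1}$ to obtain
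$$
\int_{j/\mu}^{(j+1)/\mu}\|\mathbf Ae^{-\sigma\mathcal P}u\|^2d\sigma\lesssim\mu^{2m-1}e^{-j}\|u\|^2\qquad(j\ge1).
$$
The left side of (5.1) is then $\lesssim(\mu T)^{2m-1}e^{-\mu T}\|u\|^2$. This proves (5.1).

Define
$$
K_T=T^m\mathbf A\int_1^2e^{-sT\mathcal P}ds .
$$
Complex conjugates of dominated symbols are dominated, so (5.1) also applies to the product $\mathbf A^*\mathbf A$ of length $2m$. For $T\le T'$ it gives
$$
\|K_T^*K_{T'}\|\le T^m\|\mathbf A^*K_{T'}\|\lesssim(T/T')^m.\tag{5.2}
$$

Put $v_T=(1+T\mathcal P)^{-2}u$ and $u_T=T\mathcal Pv_T$. Since $\mathcal P$ is accretive,
$$
-T\frac d{dT}\|(1+T\mathcal P)^{-1}u\|^2=2\operatorname{Re}\big(T\mathcal Pv_T,(1+T\mathcal P)v_T\big)\ge2\|u_T\|^2 .
$$
Thus $\int_0^\infty\|u_T\|^2\,dT/T\le\frac12\|u\|^2$.

Scaling and analytic continuation give a constant $c_m>0$ such that
$$
\int_0^\infty T^m\Big(\int_1^2e^{-sT\zeta}ds\Big)\frac{T\zeta}{(1+T\zeta)^2}\,\frac{dT}T=c_m\zeta^{-m}\qquad(\operatorname{Re}\zeta>0).
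$$
The operator $\mathcal P$ is bounded, with spectrum in the open right half-plane. Hence $c_m\mathbf A\mathcal P^{-m}u=\int_0^\infty K_Tu_T\,dT/T$. By (5.2) and Schur's test,
$$
\|\mathbf A\mathcal P^{-m}u\|^2\lesssim\iint\min\Big(\frac T{T'},\frac{T'}T\Big)^m\|u_T\|\,\|u_{T'}\|\,\frac{dT}T\frac{dT'}{T'}\lesssim\|u\|^2 .\qquad∎
$$

## 6. Proofs of Theorems 1 and 2

We return to the notation of Section 1, and put $\mathcal P=B+if^w$.

### 6.1 Localization

For points $(x_j,\xi_j)$, put
$$
\lambda_j=\langle\xi_j\rangle/2,\qquad\mu_j=\lambda_j^\varepsilon,\qquad\Gamma_j=|dx|^2+\lambda_j^{-2}|d\xi|^2 .
$$
Choose the points so that the $\Gamma_j$-balls of radius $1/20$ about them cover $\mathbb R^{2n}$, and the unit balls $\Omega_j$ have bounded overlap. On $\Omega_j$ we have $\lambda_j\le\langle\xi\rangle\le3\lambda_j$.

Choose cutoffs
$$
\phi_j\prec\phi_j'\prec\psi_j\prec\psi_j'\prec\psi_j'',\qquad\sum\phi_j^2=1,
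$$
with values in $[0,1]$, supported in $\Omega_j$ and bounded in $S(1,\Gamma_j)$. Here $\phi\prec\psi$ means that $\psi=1$ on a neighbourhood of $\operatorname{supp}\phi$ of fixed $\Gamma_j$-size. Set
$$
b_j=\psi_j''b_\varepsilon+(1-\psi_j'')\mu_j,\qquad B_j=b_j^w,\qquad\mathcal P_j=B_j+i(\psi_j''f)^w .
$$
After a translation and a symplectic dilation, these are data as in Section 2, uniformly in $j$. Indices with bounded $\lambda_j$ contribute only $O(\|u\|)$ below, and we discard them.

Let $\mathcal F$ consist of those boxes of $b_j$, constructed with $f=0$, that meet $\operatorname{supp}\psi_j$, for all $j$. By (3.1), this is a family of testing boxes with $\delta=\varepsilon/10$. Each box has $\Gamma_j$-diameter $O(\lambda_j^{-\delta})$. It therefore lies where $\psi_j'=1$ and $b_j=b_\varepsilon$.

### 6.2 Conditions 1 and 2 each imply condition 3

Either condition gives $|(a^wu,u)|\lesssim\|Bu\|\,\|u\|$. Modulo uniformly bounded operators,
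$$
((\psi_j')^2a)^w=(\psi_j')^wa^w(\psi_j')^w,\qquad B(\psi_j')^w=B_j(\psi_j')^w .
$$
By (2.1), $\|[B_j,(\psi_j')^w]u\|^2\lesssim(B_ju,u)\lesssim\|B_ju\|^2$. It follows that
$$
|(((\psi_j')^2a)^wu,u)|\lesssim\|B_ju\|\,\|u\|.
$$
By Lemma 3.2, $(\psi_j')^2a$ is dominated, uniformly in $j$. This gives condition 3.

### 6.3 Condition 3 implies (1.2), and proof of Theorem 2

We treat two cases together:

- $f=0$, and $a_1,\dots,a_m$ satisfy condition 3;
- $f$ is arbitrary, $m=1$, and $a_1=b_\varepsilon$.

In both cases the symbols $\psi_ja_i$ are dominated with respect to $b_j$. Put $\mathbf A_j=(\psi_ja_1)^w\cdots(\psi_ja_m)^w$. We claim that
$$
\|\phi_j^w\mathbf A_jv\|\lesssim\|(\phi_j')^w\mathcal P_j^mv\|+\|v\|.\tag{6.1}
$$

Choose $\phi_j\prec\zeta_0\prec\dots\prec\zeta_K\prec\phi_j'$ with $K\varepsilon\ge4m$. Theorem 5.1 bounds the left side of (6.1) by a constant times $\|\mathcal P_j^m\zeta_0^wv\|+\|v\|$.

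We have $\mu_j^{1/2}[\mathcal P_j,\zeta_l^w]\equiv c_l^w$, where $c_l\in S(\lambda_j^2,\Gamma_j)$ is supported in $\operatorname{supp}\zeta_l$. By Glaeser's inequality,
$$
|c_l|\lesssim\mu_j^{1/2}(b_j^{1/2}+1)\lesssim b_j,
$$
so $c_l$ is dominated. In both of our cases,
$$
[\mathcal P_j^m,\zeta_l^w]\equiv\mu_j^{-1/2}\sum_{i=0}^{m-1}B_j^i\,c_l^w\,B_j^{m-1-i}\zeta_{l+1}^w .
$$
Theorem 5.1 therefore gives
$$
\|\mathcal P_j^m\zeta_l^wv\|\lesssim\|(\phi_j')^w\mathcal P_j^mv\|+\mu_j^{-1/2}\|\mathcal P_j^m\zeta_{l+1}^wv\|+\|v\|.
$$
Iterating proves (6.1), since $\mu_j^{-K/2}\lambda_j^{2m}\le1$.

Put $u_j=\psi_j^wu$. To sum over $j$, use the $S_{1,0}$ calculus with Hilbert-space-valued symbols. The families of cutoffs are $\ell^2$-valued symbols, and the localized symbols are diagonal operator-valued symbols. Powers of the scalar $\mu_j$ are absorbed into $\phi_j'$. By the nesting of supports, both
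$$
\big(\phi_j^w(a_1^w\cdots a_m^w-\mathbf A_j\psi_j^w)\big)_j\quad\text{and}\quad\big((\phi_j')^w(\mathcal P^m-\mathcal P_j^m\psi_j^w)\big)_j
$$
have order $-\infty$. Also, $\sum(\phi_j^w)^2$ is elliptic of order zero. Hence
$$
\begin{aligned}
\|a_1^w\cdots a_m^wu\|^2&\lesssim\sum_j\|\phi_j^w\mathbf A_ju_j\|^2+\|u\|^2\\
&\lesssim\sum_j\big(\|(\phi_j')^w\mathcal P_j^mu_j\|^2+\|u_j\|^2\big)+\|u\|^2\\
&\lesssim\|\mathcal P^mu\|^2+\|u\|^2 .
\end{aligned}
$$
Since $\operatorname{Re}\mathcal P\ge1$, we have $\|u\|\le\|\mathcal P^mu\|$. The first case proves (1.2), and in particular condition 2. The second proves Theorem 2, because $if^w=\mathcal P-B$.

### 6.4 Condition 3 implies condition 1

We first check that $\mathcal S$ is a core for all powers of $B$. As in [ER], use the identity
$$
\operatorname{Re}(TBu,Tu)=(BTu,Tu)+\tfrac12([T,[T,B]]u,u),
$$
here with $T=\langle D\rangle^\sigma\langle\theta D\rangle^{-2}$. The double commutator has order $2\sigma$, uniformly for $0<\theta\le1$. Letting $\theta\to0$ shows that $u,Bu\in H^\sigma$ implies $u\in H^{\sigma+\varepsilon/2}$.

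Thus $\ker B^*\subset H^\infty$, and positivity gives $\ker B^*=0$. So $B$ is essentially self-adjoint, and $B^{-1}H^\infty=H^\infty$. It follows that $H^\infty$, and hence $\mathcal S$, is a core for every $B^m$.

If $a$ satisfies condition 3, so does $\bar a$. By condition 2, both $a^wB^{-1}$ and $B^{-1}a^w$ extend to bounded operators. Interpolation shows that $B^{-1/2}a^wB^{-1/2}$ is bounded. This is condition 1, and Theorem 1 is proved. ∎

## 7. The corollaries, and necessity of the loss

**Proof of Corollary 3.** By (1.2) and the core property, $D(B^m)\subset D((a^w)^m)$ for every positive integer $m$. Interpolation gives all real $\sigma\ge0$.

In the subelliptic case take $\varepsilon=\gamma$. Then $B$ and $B_0$ have equivalent forms. For $R\ge1$, a cutoff at $|\xi|\approx R$ gives
$$
B-B_0=R^{-\gamma}q_R(D)+r_R(D),
$$
where $r_R$ has compact support and $q_R$ is bounded in $S^{2\gamma}$. The $q_R$ satisfy condition 1 uniformly. Expanding $B_0^m$ and applying (1.2), we get
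$$
\|B^mu\|\le\|B_0^mu\|+CR^{-\gamma}\|B^mu\|+C_R\|u\|.
$$
For large $R$ this gives $\|B^mu\|\lesssim\|B_0^mu\|$. The core argument of §6.4 also applies to $B_0$, and the assertions follow. ∎

**Proof of Corollary 4.** Modulo bounded operators, $H=b^w$ and $X_0=if^w$, where $b=\sum c_{ij}\xi_i\xi_j$ and $f=X_0\cdot\xi$. Since $\|X_lu\|^2\le(Hu,u)$ for $l=1,2$, the operator $X_1X_2$ satisfies condition 1. Apply Theorems 1 and 2. For the last assertion take $\varepsilon<\gamma$ and use $\|u\|_\varepsilon\le\theta\|u\|_\gamma+C_\theta\|u\|$ with $\theta$ small. ∎

**Proposition 7.1.** *There is $0\le W\in C_c^\infty(\mathbb R)$ such that (1.1) fails with $\varepsilon=0$ for $a=\xi_1^2$ and $b=\xi_1^2+W(x_1)\xi_2^2$.*

*Proof.* Fix a nonzero $0\le\varphi\in C_c^\infty(-1,1)$. For $j\ge3$, let $w_j$ solve $w_j''=j\varphi(jy)w_j$, with $w_j=1$ for $y\le-1/j$. Then $w_j\ge1$, and Gronwall's lemma bounds $w_j$ uniformly in $C^1[-1,1]$. Let $v_j=\zeta w_j$, where $\zeta\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. Then
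$$
\|v_j''\|\gtrsim j^{1/2},\qquad\|v_j\|+\|-v_j''+j\varphi(jy)v_j\|\lesssim1 .
$$
Put
$$
W(x)=\sum_{j\ge3}\omega_j^{-2}\,4^jj\,\varphi\big(j(2^jx-4)\big),
$$
where $\omega_j$ grows so fast that $W$ is smooth. The intervals $|2^jx-4|\le1$ are disjoint.

By Fourier transformation in $x_2$, (1.1) with $\varepsilon=0$ would imply
$$
\|v''\|\le C\big(\|-v''+\omega^2Wv\|+\|v\|\big)
$$
uniformly in $\omega$. Taking $\omega=\omega_j$ and $v(x)=v_j(2^jx-4)$ gives $j^{1/2}\lesssim1$, a contradiction. ∎
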